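\documentclass{amsart}
\usepackage{amssymb, mathtools, enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{lem}[equation]{Lemma}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{conj}[equation]{Conjecture}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{setup}[equation]{Setup}
\newtheorem{ex}[equation]{Example}

\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Perf}{Perf}
\DeclareMathOperator{\chr}{char}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\ann}{ann}
\DeclareMathOperator{\height}{height}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathsf{fl}}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\del}{\partial}
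\newcommand{\wt}[1]{\widetilde{#1}}

\title{The Total Rank Conjecture in Mixed Characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Total Rank Conjecture for all commutative Noetherian rings, together with its extension to short complexes. We also show that a module of finite length attains the bound only if it is a quotient of the ring by a regular sequence. For complexes of arbitrary length, we prove the Generalized Total Rank Conjecture over every local ring of characteristic two, and we show that it fails in mixed characteristic $(0,2)$. It follows that a local ring $R$ of dimension at least $12$ satisfies the generalized conjecture if and only if $\dim R/2R=\dim R$.
\end{abstract}

\maketitle

\section{Introduction}

The Koszul complex on a system of parameters of a $d$-dimensional local ring has rank $\binom di$ in degree $i$, and so has total rank $2^d$. The rank conjectures of commutative algebra say that, under suitable hypotheses, no free complex with finite length homology is smaller. The Buchsbaum-Eisenbud-Horrocks conjecture asks for this degree by degree, for free resolutions. We are concerned with the bound on the sum, which was proposed by Avramov; see \cite{AB}.

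\begin{conj}[Total Rank Conjecture]\label{conj:TRC}
Let $R$ be a commutative Noetherian ring with connected spectrum, and let $P$ be a finite resolution of a nonzero module $M$ by finitely generated projective modules. Then $\sum_i\rank P_i\ge 2^{c}$, where $c=\height\ann M$.
\end{conj}

VandeBogert and Walker \cite{VW} enlarged the conjecture so that it has content for local rings that are not Cohen-Macaulay.

\begin{defn}
A \emph{tiny complex} over a local ring of dimension $d$ is a complex $0\to P_d\to\cdots\to P_0\to 0$ of finite rank free modules whose homology is nonzero and of finite length.
\end{defn}

\begin{conj}[Extended Total Rank Conjecture \cite{VW}]\label{conj:ext}
A tiny complex over a local ring of dimension $d$ has total rank at least $2^d$. The only ones of total rank $2^d$ are the Koszul complexes on systems of parameters.
\end{conj}

Walker \cite{Walker} proved Conjecture \ref{conj:TRC} for rings of odd prime characteristic, and for $2$-torsion free modules over locally complete intersections. The inequality in Conjecture \ref{conj:ext} is proved in \cite{VW} for all rings containing a field. In mixed characteristic, those papers reach only quasi-Roberts rings of odd residual characteristic, and the weaker bound $2^{d-1}$ in residual characteristic $2$. Their results on equality also require a Cohen-Macaulay quasi-Roberts ring. Our main theorem has no hypothesis on the ring.

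\begin{thm}\label{thm:main}
Let $R$ be a local ring of dimension $d$ and let $P$ be a tiny complex over $R$. Then
$$
\sum_i\rank P_i\ge 2^d.
$$
If equality holds, then $\rank P_i=\binom di$ for all $i$, and $H_0(P)\cong R/(a_1,\dots,a_d)$ for a system of parameters $a_1,\dots,a_d$. If moreover $R$ is Cohen-Macaulay, then $P$ is isomorphic to the Koszul complex on $a_1,\dots,a_d$.
\end{thm}

The Cohen-Macaulay hypothesis in the last sentence cannot be dropped: Example \ref{ex:nonCM} shows that the second assertion of Conjecture \ref{conj:ext} is false without it.

\begin{cor}\label{cor:TRC}
The Total Rank Conjecture holds for all commutative Noetherian rings, as does its version for short complexes. A module of finite length over a $d$-dimensional local ring has total Betti number $2^d$ if and only if it is the quotient of the ring by a regular sequence of length $d$.
\end{cor}

We describe the proof, and what it takes from earlier work. Walker's method bounds the length of $H(P\otimes P)$ from above in terms of the total rank of $P$, and from below by the Euler characteristic of the second Adams operation $\psi^2[P]=[S^2P]-[\Lambda^2P]$. Over a singular ring of characteristic $p$ one measures lengths asymptotically along the Frobenius. In mixed characteristic we use instead Faltings' normalized length on a perfectoid algebra, as developed in \cite{CLMST}. The resulting Euler characteristic behaves like Dutta multiplicity, by a descent argument in $K$-theory from the recent work of OpenAI \cite{OAI} and Ma \cite{Ma} on Serre's positivity conjecture. With these tools, the inequality in odd residual characteristic is a direct adaptation of \cite{Walker}.

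Residual characteristic $2$ needs a new argument, even for regular rings. The tensor square does not split, and the substitute used in \cite{VW}, a natural surjection $S^2\to\Lambda^2$, exists only when $2=0$. We bring in the divided square $\Gamma^2$ and compare the sequences
$$
0\to\Lambda^2\to T^2\to S^2\to 0\qquad\text{and}\qquad 0\to\Gamma^2\to T^2\to\Lambda^2\to 0,
$$
which exist over any ring. For a tiny complex, the norm map $S^2\to\Gamma^2$ is almost an isomorphism on homology in degrees at least $2$. This forces the connecting maps of the two sequences to have images of equal length in those degrees, much as the Herbrand quotient of a finite module is $1$. The lower bound follows, in all characteristics at once. For the case of equality we prove a version of the Ferrand-Vasconcelos theorem that tolerates errors of normalized length zero.

Our other results concern longer complexes. Say that a local ring of dimension $d$ satisfies the \emph{Generalized Total Rank Conjecture} if every bounded complex of finite rank free modules with nonzero finite length homology has total rank at least $2^d$. Iyengar and Walker \cite{IW} showed that this fails when $d\ge8$ and the residual characteristic is not $2$. In characteristic $2$, the main theorem of \cite{VW} gives the bound for complexes in degrees $[0,d+1]$. VandeBogert \cite{V} recently proved it for all complexes over \emph{regular} rings of characteristic $2$, and deduced Carlsson's conjecture. Applying his Tate construction over the perfection of the ring, we remove the regularity hypothesis.

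\begin{thm}\label{thm:char2}
Every local ring of characteristic $2$ satisfies the Generalized Total Rank Conjecture. Consequently, over a local ring $R$ of residual characteristic $2$, every bounded complex of finite rank free modules with nonzero finite length homology has total rank at least $2^{\dim R/2R}$.
\end{thm}

The remaining rings are those in which $2$ is part of a system of parameters. Theorems \ref{thm:main} and \ref{thm:char2} suggest that the generalized conjecture might hold for these too. It does not.

\begin{thm}\label{thm:counter}
Let $R$ be a local ring of dimension $d\ge 12$ in which $2$ is part of a system of parameters, for example $\Z_2[[x_2,\dots,x_d]]$. There is a complex of finite rank free $R$-modules, concentrated in degrees $[0,d+2]$, with nonzero finite length homology and total rank less than $2^d$. Its total rank may be taken to be at most $(\frac34+\varepsilon_d)2^d$, where $\varepsilon_d$ depends only on $d$ and tends to $0$.
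\end{thm}

\begin{cor}\label{cor:class}
A local ring $R$ of dimension $d\ge12$ satisfies the Generalized Total Rank Conjecture if and only if $\dim R/2R=d$.
\end{cor}

When $2$ is part of a system of parameters, we leave two questions open. One is whether the bound $2^d$ holds for complexes in degrees $[0,d+1]$. The other is the optimal asymptotic constant for arbitrary complexes, which by our results lies between $\frac12$ and $\frac34$. We also note that \cite{V} treats differential modules with free flags, whereas we consider only complexes.

\subsection{Organization of this paper}
Section \ref{sec:background} recalls power operations and normalized lengths. Section \ref{sec:adams} computes the effect of $\psi^2$ on normalized Euler characteristics. Theorem \ref{thm:main} is proved in Section \ref{sec:TRC}, Theorem \ref{thm:char2} in Section \ref{sec:char2}, and Theorem \ref{thm:counter} in Section \ref{sec:counter}. The last two proofs do not use Sections \ref{sec:adams} and \ref{sec:TRC}.

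\subsection{Notation}
Local rings are commutative and Noetherian. For a local ring $(R,\fm,k)$, we denote by $\Perf(R)$ the category of bounded complexes of finite rank free modules, and by $\Perf^\fl(R)$ the subcategory of those with finite length homology. The Grothendieck group of the latter is $K_0^\fl(R)$. We put
$$
\rank P=\sum_i\rank P_i\qquad\text{and}\qquad \beta(P)=\sum_i\dim_kH_i(P\otimes_Rk).
$$
Every $P\in\Perf(R)$ is the direct sum of a contractible complex and a minimal one, whose rank in degree $i$ is $\dim_kH_i(P\otimes_Rk)$. Unadorned tensor products are over $R$.

\section{Background}\label{sec:background}

\subsection{Power operations}
Let $E$ be a finite rank free module. Write $T^2E=E\otimes E$, let $S^2E$ and $\Lambda^2E$ be the symmetric and exterior squares, and let $\Gamma^2E\subseteq T^2E$ be the submodule of symmetric tensors. The \emph{norm map} $\nu\colon S^2E\to\Gamma^2E$ sends $xy$ to $x\otimes y+y\otimes x$. It is an isomorphism when $2$ is a unit. Over a field of characteristic $2$, a computation with a basis gives a natural exact sequence
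\begin{equation}\label{eq:norm}
0\to FE\to S^2E\xrightarrow{\ \nu\ }\Gamma^2E\to FE\to0,
\end{equation}
where $F$ is base change along the Frobenius. The kernel of $\nu$ is spanned by the squares $x^2$, and its cokernel by the classes of the tensors $x\otimes x$.

A functor $G$ on free modules extends to a functor $\wt G$ on nonnegatively graded complexes by the Dold-Kan correspondence. We use the following standard facts; see \cite{DP} and \cite[\S2.1]{VW}. Exact sequences of functors give exact sequences of complexes, and an additive functor is extended termwise. The extensions of $T^2,S^2,\Lambda^2,\Gamma^2$ commute with base change and preserve $\Perf^\fl(R)$. There is a homotopy equivalence $\wt{T^2}P\simeq P\otimes P$ and an isomorphism $H_0(\wt{\Lambda^2}P)\cong\Lambda^2H_0(P)$. Finally, over any ring there are degreewise split exact sequences
\begin{gather}
0\to\wt{\Lambda^2}P\to\wt{T^2}P\to\wt{S^2}P\to0,\label{eq:ses1}\\
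0\to\wt{\Gamma^2}P\to\wt{T^2}P\to\wt{\Lambda^2}P\to0.\label{eq:ses2}
\end{gather}

Gillet and Soul\'e \cite{GS} construct an additive endomorphism $\psi^2$ of $K_0^\fl(R)$ with the following properties. It commutes with base change along finite local homomorphisms. It satisfies $\psi^2[P]=[\wt{S^2}P]-[\wt{\Lambda^2}P]$ for nonnegatively graded $P$. It multiplies the class of the Koszul complex on a system of parameters by $2^{\dim R}$.

\subsection{Normalized lengths}

\begin{setup}\label{setup}
Let $k$ be an algebraically closed field of characteristic $p>0$ and let $d\ge1$. Let $A$ be either $k[[x_1,\dots,x_d]]$ or $W(k)[[x_2,\dots,x_d]]$; in the second case put $x_1=p$. Let $(R,\fm,k)$ be the integral closure of $A$ in a finite normal extension of its fraction field, and let $G$ be the automorphism group of this extension.

Put $A_n=A[x_1^{1/p^n},\dots,x_d^{1/p^n}]$. In characteristic $p$, let $A_\infty=\bigcup A_n$ and let $B$ be the perfection of $R$. In mixed characteristic, let $A_\infty$ be the $p$-adic completion of $\bigcup A_n$, and let $B=(R\otimes_AA_\infty)_{\mathrm{perfd}}$ be the perfectoidization of Bhatt and Scholze \cite{BS}. By functoriality, the action of $G$ on $R$ extends to an action on $B$ by $A_\infty$-algebra automorphisms.
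\end{setup}

\begin{lem}\label{lem:reduce}
Let $R_0$ be a local ring of dimension $d\ge1$ and positive residual characteristic. There is a local homomorphism $R_0\to R$, with $R$ as in Setup \ref{setup} of dimension $d$, along which base change preserves non-exact complexes with finite length homology.
\end{lem}

\begin{proof}
Pass to a complete flat local extension whose closed fiber is an algebraically closed field, and then to its quotient by a minimal prime of dimension $d$. By Cohen's theorem this domain is finite over a ring $A$ as above. Take the integral closure $R$ of $A$ in a normal closure of its fraction field. Then $R$ is local and finite over $A$, because $A$ is a complete local domain. The maximal ideal of $R_0$ generates an $\fm$-primary ideal, and the assertion follows.
\end{proof}

We recall Faltings' \emph{normalized length} $\lambda(N)\in[0,\infty]$ of an $A_\infty$-module $N$ killed by a power of $(x_1,\dots,x_d)$; see \cite[\S2.2]{CLMST}. If $N=N_n\otimes_{A_n}A_\infty$ is finitely presented, then $\lambda(N)=p^{-nd}\ell(N_n)$. For a finitely generated module one takes the infimum over finitely presented modules mapping onto it. In general one takes the supremum over finitely generated submodules. The function $\lambda$ is additive on short exact sequences. In characteristic $p$, the Frobenius of $A_\infty$ carries $A_{n+1}$ isomorphically onto $A_n$, and so base change along it satisfies
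\begin{equation}\label{eq:frob}
\lambda(FN)=p^d\lambda(N).
\end{equation}

Call a $B$-module \emph{null} if it is killed by a power of $\fm$ and has normalized length zero. The null modules form a Serre subcategory. Any direct sum of copies of a null module $N$ is null, and hence so is $\Tor_j^B(N,N')$ for every $B$-module $N'$.

\begin{prop}[\cite{CLMST}]\label{prop:B}
In Setup \ref{setup} we have $1\le\lambda(B/\fm B)<\infty$. Moreover, for $y=x_1^n,\dots,x_d^n$ with $n\ge1$, the Koszul homology $H_i(y;B)$ is null for all $i>0$.
\end{prop}

\begin{proof}
In mixed characteristic, the first assertion is \cite[Corollary 4.0.18 and Proposition 4.0.20]{CLMST}, and the second is \cite[Corollary 4.0.4 and Proposition 4.0.10]{CLMST}.

In characteristic $p$, it is shown in \cite{CLMST} that $\lambda(B/\fm B)$ is the Hilbert-Kunz multiplicity of $R$, which gives the first assertion. For the second, choose $0\ne c\in A$ such that multiplication by $c$ on $R$ factors through a free $A$-module. Taking $q$-th roots, for $q$ a power of $p$, shows that $c^{1/q}$ kills $H_i(y;R^{1/q})$ for $i>0$. Therefore every $c^{1/q}$ kills $H_i(y;B)$. Each cyclic submodule of the latter thus has normalized length at most
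$$
\lambda\bigl(A_\infty/(y,c^{1/q})\bigr)=q^{-d}\,\ell\bigl(A/(x_1^{nq},\dots,x_d^{nq},c)\bigr),
$$
and this tends to $0$ because $\dim A/cA<d$.
\end{proof}

For $P\in\Perf^\fl(R)$, define
$$
h_i^B(P)=\lambda\bigl(H_i(P\otimes B)\bigr),\qquad h^B(P)=\sum_ih_i^B(P),\qquad\chi^B(P)=\sum_i(-1)^ih_i^B(P).
$$
The next lemma shows that these numbers are finite, so $\chi^B$ defines a homomorphism $K_0^\fl(R)\to\mathbb R$. The lemma replaces the results of Roberts used in \cite[\S2.2]{VW}. The use of a Koszul complex in its proof is as in \cite{BHM,Ma}.

\begin{lem}\label{lem:basic}
In Setup \ref{setup}, let $P\in\Perf^\fl(R)$.
\begin{enumerate}[\rm(1)]
\item Each $h_i^B(P)$ is finite, and $h_i^B(P)=0$ if $H_{i+d}(P\otimes k)=0$.
\item If $H_i(P)$ is the lowest nonzero homology module of $P$, then $h_i^B(P)>0$.
\item We have $h^B(P\otimes P)\le\rank(P)\,h^B(P)$.
\end{enumerate}
In particular, a tiny complex satisfies $\chi^B(P)=h^B(P)=h_0^B(P)>0$.
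\end{lem}

\begin{proof}
We may assume $P$ is minimal. Choose $n$ so that each $x_j^n$ acts null-homotopically on $P$, and let $K$ be the Koszul complex on $y=x_1^n,\dots,x_d^n$. Then the shift $P[d]$ is a direct summand of $P\otimes K$. So $H_i(P\otimes B)$ is a summand of $H_{i+d}(P\otimes K\otimes B)$. The spectral sequence with terms $H_a(P\otimes H_b(y;B))$ and Proposition \ref{prop:B} give
$$
h_i^B(P)\le\rank(P_{i+d})\,\lambda(B/yB)\le\rank(P_{i+d})\,\ell(R/yR)\,\lambda(B/\fm B).
$$
This proves (1). In (2), the module $H_i(P\otimes B)=H_i(P)\otimes B$ maps onto $B/\fm B$. For (3), filter $P\otimes P$ by the brutal truncations of the first factor.
\end{proof}

\section{The Second Adams Operation and Normalized Lengths}\label{sec:adams}

Throughout this section we work in Setup \ref{setup}. Our goal is the following formula.

\begin{thm}\label{thm:adams}
For all $\alpha\in K_0^\fl(R)$ we have $\chi^B(\psi^2\alpha)=2^d\chi^B(\alpha)$.
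\end{thm}

We claim no novelty for this theorem. The corresponding formula for Dutta multiplicity is due to Kurano and Roberts \cite{KR}. The comparison of $\chi^B$ with Dutta multiplicity in mixed characteristic, by descent in $K$-theory, is due to OpenAI \cite{OAI} and Ma; see \cite[\S2]{Ma} and the references there. Averaging over a Galois group in this context goes back to Kurano \cite{Kurano}. We include a proof so that the argument can be checked without those sources.

\begin{prop}\label{prop:descent}
Base change gives an isomorphism $K_0^\fl(A)_\Q\cong K_0^\fl(R)_\Q^G$.
\end{prop}

\begin{proof}
Let $Y$ be a separated scheme of finite type over $A$, with closed fiber $Y_0$. Put $Y_R=Y\times_A\Spec R$. Let $E_*(Y)$ denote the rational homotopy groups of the fiber of $KH(Y)\to KH(Y\setminus Y_0)$, where $KH$ is homotopy $K$-theory. We use three facts.

\begin{enumerate}[(a)]
\item Let $Y'\to Y$ be proper and an isomorphism outside a closed subscheme $Z\subseteq Y$, and let $Z'$ be the preimage of $Z$. Then there is a natural long exact sequence
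$$
\cdots\to E_n(Y)\to E_n(Y')\oplus E_n(Z)\to E_n(Z')\to E_{n-1}(Y)\to\cdots.
$$
This is Cisinski's descent theorem \cite{Cisinski}. In particular $E_*(Y)=E_*(Y_{\mathrm{red}})$.

\item If $f\colon Y'\to Y$ is finite locally free of constant degree $r>0$, there is a transfer $f_*$ that commutes with base change, and $f_*f^*$ is multiplication by $[f_*\mathcal O_{Y'}]$. This class is a unit in $K_0(Y)_\Q$, since it differs from $r$ by a nilpotent element.

\item We have $E_0(\Spec A)=K_0^\fl(A)_\Q$ and $E_0(\Spec R)=K_0^\fl(R)_\Q$. Indeed, Weibel \cite{Weibel} proved that $NK_*(S)[1/p]\cong NK_*(S[1/p])$ for every commutative ring $S$. So the fiber of $K(S)\to KH(S)$ is rationally unchanged when $S$ is replaced by $S[1/p]$. By Zariski descent the same holds for quasi-compact separated schemes. Since $Y$ and $Y\setminus Y_0$ agree after inverting $p$, the $K$-theory and $KH$-theory of $Y$ with supports in $Y_0$ agree rationally. Now apply the localization theorem of \cite{TT}.
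\end{enumerate}

Call $Y$ \emph{good} if $E_*(Y)\to E_*(Y_R)^G$ is bijective. By (c), it suffices to prove that every $Y$ is good. Taking $G$-invariants is exact on rational vector spaces. So in (a), if three of the schemes $Y,Y',Z,Z'$ are good, then so is the fourth. In (b), if $Y'$ is good then so is $Y$, because the comparison map for $Y$ is a retract of the one for $Y'$.

We argue by induction on $\dim Y$, the empty scheme being good. By (a) and induction on the number of irreducible components, we may assume $Y$ is integral. Choose an integral closed subscheme $X\subseteq Y_R$ that dominates $Y$. By the flattening theorem \cite{RG}, there is a blow-up $Y'\to Y$ along a proper closed subscheme such that the strict transform $X'$ of $X$ is finite and flat over $Y'$. The center and the exceptional locus have smaller dimension than $Y$, so they are good. It therefore suffices to show that $X'$ is good. The scheme $X'$ is integral, has dimension at most $\dim Y$, and maps to $\Spec R$. So we may assume that $Y$ is integral and that $Y_R\to Y$ has a section $\sigma$.

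Let $H\subseteq G$ be the stabilizer of $\sigma$. Let $Z\subsetneq Y$ be the closed set where $\sigma$ meets $g\sigma$ for some $g\notin H$. The group $G$ acts transitively on the geometric fibers of $\Spec R\to\Spec A$ \cite[Ch.~V, \S2]{Bourbaki}. Hence the sections $g\sigma$ define a finite equivariant surjection $G/H\times Y\to(Y_R)_{\mathrm{red}}$, which is an isomorphism over $Y\setminus Z$. Applying (a) and taking invariants, we get an exact sequence
$$
\cdots\to E_n(Y_R)^G\to E_n(Y)\oplus E_n(Z_R)^G\to E_n(Z)\to\cdots.
$$
Here $E_n(Y_R)^G\to E_n(Y)$ and $E_n(Z_R)^G\to E_n(Z)$ are given by $\sigma^*$, up to sign, and $\sigma^*$ is left inverse to the comparison map. The second of these maps is bijective for all $n$, since $Z$ is good. Hence so is the first, and $Y$ is good.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:adams}]
The action of $G$ on $B$ is $A_\infty$-linear. So for $g\in G$ and $P\in\Perf^\fl(R)$, the complexes $g^*P\otimes B$ and $P\otimes B$ are isomorphic over $A_\infty$. Thus $\chi^B\circ g^*=\chi^B$.

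Since $A$ is regular, $K_0^\fl(A)$ is generated by the class of the Koszul complex on $x_1,\dots,x_d$. By Proposition \ref{prop:descent}, the average $\bar\alpha=|G|^{-1}\sum_gg^*\alpha$ is a rational multiple of the corresponding class over $R$. Hence $\psi^2\bar\alpha=2^d\bar\alpha$. As $\psi^2$ commutes with each $g^*$, we conclude that
$$
\chi^B(\psi^2\alpha)=\chi^B(\psi^2\bar\alpha)=2^d\chi^B(\bar\alpha)=2^d\chi^B(\alpha).\qedhere
$$
\end{proof}

\section{The Total Rank Conjecture}\label{sec:TRC}

We first bound the homology of the tensor square from below, and then analyze equality. Until the proof of Theorem \ref{thm:main}, the ring $R$ is as in Setup \ref{setup} and $P$ is a tiny complex over $R$.

\begin{lem}\label{lem:SGamma}
For all $j\ge2$ we have $h_j^B(\wt{S^2}P)=h_j^B(\wt{\Gamma^2}P)$.
\end{lem}

\begin{proof}
If $p$ is odd, the norm map is an isomorphism. Suppose $p=2$, and let $C\in\Perf^\fl(R)$ be the cone of $\nu\colon\wt{S^2}P\to\wt{\Gamma^2}P$. Then $C\otimes k$ is the cone of the norm map of $P\otimes k$. By \eqref{eq:norm}, the kernel and the cokernel of that map are both $F(P\otimes k)$, which is concentrated in degrees $[0,d]$. Therefore $H_j(C\otimes k)=0$ for $j>d+1$. Lemma \ref{lem:basic}(1) gives $h_j^B(C)=0$ for $j\ge2$, and the long exact sequence of the cone finishes the proof.
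\end{proof}

The following inequality is the heart of the proof. For Cohen-Macaulay rings of characteristic $2$, an inequality of the same shape appears in \cite[\S3]{VW}.

\begin{prop}\label{prop:key}
We have
$$
h^B(P\otimes P)\ \ge\ \chi^B(\wt{S^2}P)-\chi^B(\wt{\Lambda^2}P)+2h_0^B(\wt{\Lambda^2}P).
$$
\end{prop}

\begin{proof}
Write $T,S,L,\Gamma$ for the complexes obtained by tensoring $\wt{T^2}P$, $\wt{S^2}P$, $\wt{\Lambda^2}P$, $\wt{\Gamma^2}P$ with $B$. Let $t_j,s_j,l_j,g_j$ be the normalized lengths of their $j$-th homology modules. The sequences \eqref{eq:ses1} and \eqref{eq:ses2} have connecting maps
$$
H_j(S)\to H_{j-1}(L)\qquad\text{and}\qquad H_j(L)\to H_{j-1}(\Gamma).
$$
Let $r_j$ and $u_j$, respectively, be the normalized lengths of their images. Truncating the two long exact sequences at these images gives
$$
r_j=\sum_{i\ge j}(-1)^{i-j}(s_i-t_i+l_i),\qquad u_j=\sum_{i\ge j}(-1)^{i-j}(l_i-t_i+g_i).
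$$
By Lemma \ref{lem:SGamma}, it follows that $r_j=u_j$ for all $j\ge2$.

For $j\ge2$, the exact sequence $H_{j+1}(L)\to H_j(\Gamma)\to H_j(T)$ now yields
\begin{equation}\label{eq:even}
s_j=g_j\le t_j+u_{j+1}=t_j+r_{j+1}\le t_j+s_{j+1}.
\end{equation}
The exact sequence $H_1(S)\to H_0(L)\to H_0(T)\to H_0(S)\to0$ yields
\begin{equation}\label{eq:zero}
s_0=t_0-l_0+r_1\le t_0-l_0+s_1.
\end{equation}
Adding \eqref{eq:zero} to the inequalities \eqref{eq:even} for even $j$, we get
$$
\chi^B(\wt{S^2}P)\le\sum_{j\text{ even}}t_j-l_0.
$$
Finally, \eqref{eq:ses1} gives
$$
\chi^B(\wt{S^2}P)-\chi^B(\wt{\Lambda^2}P)=2\chi^B(\wt{S^2}P)-\sum_j(-1)^jt_j\le\sum_jt_j-2l_0.\qedhere
$$
\end{proof}

In the case of equality, \cite{Walker,VW} show that a conormal module is free and then appeal to the theorem of Ferrand and Vasconcelos \cite[2.2.8]{BH}. Here we obtain freeness only up to null modules, and the next lemma takes the place of that theorem.

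\begin{lem}\label{lem:conormal}
Suppose $P$ is minimal and $P_0=R$. Put $I=\del_1(P_1)$, $C=B/IB$ and $n=\rank P_1$. If the image of $\del_2\otimes C$ is null, then $\rank P_j\ge\binom nj$ for all $j$.
\end{lem}

\begin{proof}
Let $a_1,\dots,a_n$ be the entries of $\del_1$, and let $Z$ be the kernel of the surjection $B^n\to IB$ that they define. The quotient of $Z$ by the image of $\del_2\otimes B$ is $H_1(P\otimes B)$, which is null. So the image of $Z$ in $C^n$ is null. The coordinates of this image therefore generate a null ideal of $C$. Let $\bar C$ be the quotient of $C$ by this ideal.

The $i$-th coordinate function on $B^n$ induces a $B$-linear map $IB\to\bar C$ that sends $a_i$ to $1$ and the other $a_l$ to $0$. Pushing out $0\to IB\to B\to C\to0$ along this map gives an extension
\begin{equation}\label{eq:ext}
0\to\bar C\to E_i\to C\to0.
\end{equation}
The element $1\in C$ has a lift $v_i\in E_i$ such that $a_iv_i=1\in\bar C$ and $a_lv_i=0$ for $l\ne i$.

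Let $K$ be the Koszul complex on $a_1,\dots,a_n$ over $B$. Choose a chain map from $K$ to a free resolution of $C$ over $B$ that lifts the identity of $C$. For every $B$-module $N$ it induces maps
$$
\kappa_j\colon H_j(K\otimes_BN)\to\Tor_j^B(C,N).
$$
These are natural in $N$, they commute with connecting maps, and $\kappa_0$ is bijective. Both sides take null modules to null modules. So in the quotient of the category of $B$-modules by the null modules, the projection $C\to\bar C$ induces isomorphisms on both sides. We work in this quotient category and use these isomorphisms as identifications.

We have $H_j(K\otimes_BC)=\Lambda^j(C^n)$. Computing with the lift $v_i$ shows that the connecting map of \eqref{eq:ext} on Koszul homology is contraction $\iota_i$ with the $i$-th dual basis vector. Let $\theta_i\colon\Tor_j^B(C,C)\to\Tor_{j-1}^B(C,C)$ be the connecting map on Tor. For $i_1<\dots<i_j$ we obtain
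$$
\theta_{i_1}\cdots\theta_{i_j}\,\kappa_j=\kappa_0\,\iota_{i_1}\cdots\iota_{i_j}.
$$
Together, the maps on the right form an isomorphism $\Lambda^j(C^n)\to C^{\binom nj}$. Thus the kernel of $\kappa_j$ is null.

The cone of $P\otimes B\to C$ has null homology by Lemma \ref{lem:basic}, and it still does after derived tensor product with $C$ over $B$. Hence
$$
\binom nj\lambda(C)\le\lambda\bigl(\Tor_j^B(C,C)\bigr)=\lambda\bigl(H_j(P\otimes_RC)\bigr)\le\rank(P_j)\,\lambda(C).
$$
Since $0<\lambda(C)=h_0^B(P)<\infty$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
The case $d=0$ is clear, so assume $d\ge1$. We first prove the two numerical assertions: that $\rank P\ge2^d$, and that equality forces $\rank P_i=\binom di$ for all $i$.

If $R$ contains $\Q$, there is a tiny complex with the same ranks as $P$ over a $d$-dimensional local ring of prime characteristic; see \cite[\S4]{KR} and \cite[\S5]{VW}. So we may assume the residual characteristic is positive. By Lemma \ref{lem:reduce}, we may then assume that $R$ is as in Setup \ref{setup}.

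Combining Lemma \ref{lem:basic}, Proposition \ref{prop:key} and Theorem \ref{thm:adams} gives
\begin{equation}\label{eq:chain}
\rank(P)\,h^B(P)\ \ge\ h^B(P\otimes P)\ \ge\ 2^dh^B(P)+2h_0^B(\wt{\Lambda^2}P).
\end{equation}
As $h^B(P)>0$, we get $\rank P\ge2^d$.

Suppose that $\rank P=2^d$. Then $P$ is minimal, since otherwise it would have a tiny summand of smaller rank. By \eqref{eq:chain} we have $h_0^B(\wt{\Lambda^2}P)=0$, so $\Lambda^2H_0(P)=0$ by Lemma \ref{lem:basic}(2). Thus $H_0(P)$ is cyclic. It is nonzero because $h_0^B(P)>0$, and so $P_0=R$. Let $I$, $C$ and $n$ be as in Lemma \ref{lem:conormal}. Since the cone of $P\otimes B\to C$ has null homology,
$$
h^B(P\otimes P)=\sum_j\lambda\bigl(H_j(P\otimes C)\bigr)=\rank(P)\,\lambda(C)-2\sum_j\lambda\bigl(\im(\del_j\otimes C)\bigr).
$$
The first inequality in \eqref{eq:chain} is an equality, and $\lambda(C)=h^B(P)$. So each $\del_j\otimes C$ has null image. Lemma \ref{lem:conormal} gives $\rank P_j\ge\binom nj$ for all $j$, and hence $2^d\ge2^n$. On the other hand $n\ge d$, because $I$ is $\fm$-primary. Therefore $n=d$, and $\rank P_j=\binom dj$ for all $j$.

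Now return to an arbitrary $R$, and suppose $\rank P=2^d$. As above $P$ is minimal, and we have shown that $\rank P_0=1$ and $\rank P_1=d$. So $H_0(P)$ is the quotient of $R$ by an $\fm$-primary ideal with $d$ generators $a_1,\dots,a_d$. If $R$ is Cohen-Macaulay, these form a regular sequence, and $P$ is acyclic by the acyclicity lemma. Then $P$ and the Koszul complex are both minimal free resolutions of $H_0(P)$, so they are isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:TRC}]
In the situation of Conjecture \ref{conj:TRC}, choose a prime $\fp$ of height $c$ containing $\ann M$. Then $M_\fp$ is nonzero of finite length. Its minimal free resolution is a summand of $P_\fp$, and is tiny by the Auslander-Buchsbaum formula. So Theorem \ref{thm:main} applies. A short complex is a non-exact complex $P$ of finitely generated projective modules in degrees $[0,c]$, where $c=\height\ann H(P)$. It too becomes tiny after localizing at a prime of height $c$ in its support.

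Finally, let $M$ be a module of finite length with total Betti number $2^d$. Then $M$ is nonzero and has finite projective dimension. So $R$ is Cohen-Macaulay by the New Intersection Theorem, and Theorem \ref{thm:main} shows that $M$ is the quotient of $R$ by a regular sequence. The converse is clear.
\end{proof}

\begin{ex}\label{ex:nonCM}
Let $R=k[[a,b,z]]/(az,bz,z^2)$, a ring of dimension $2$. The complex
$$
0\to R\xrightarrow{\left(\begin{smallmatrix}b+z\\-a\end{smallmatrix}\right)}R^2\xrightarrow{\left(\begin{smallmatrix}a&b\end{smallmatrix}\right)}R\to0
$$
agrees with the Koszul complex on $a,b$ away from the closed point. So it is tiny, of total rank $4$. The entries of its two differentials generate different ideals, since $z\notin(a,b)$. It is therefore not isomorphic to a Koszul complex.
\end{ex}

\section{The Generalized Total Rank Conjecture in Characteristic 2}\label{sec:char2}

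VandeBogert \cite{V} identifies the homology of the Tate construction on $P\otimes P$ with the Frobenius pullback of $H(P)$, using that the Frobenius of a regular ring is flat. We need only an injection, which we construct directly over a perfect ring.

Let $B$ be a perfect ring of characteristic $2$, and let $(Q,\del)$ be a bounded complex of finite rank free $B$-modules. Let $T=Q\otimes_BQ$, with its usual differential $\delta$. Define $N\colon T\to T$ by $N(x\otimes y)=x\otimes y+y\otimes x$. The maps $\delta$ and $N$ commute and have square zero, so $D=\delta+N$ has square zero. Write $H(T,D)=\ker D/\im D$.

\begin{lem}\label{lem:tate}
The rule $(z_i)_i\mapsto\sum_iz_i\otimes z_i$, for cycles $z_i\in Q_i$, induces an injective $B$-linear map $F\bigl(\bigoplus_iH_i(Q)\bigr)\to H(T,D)$.
\end{lem}

\begin{proof}
Let $z,z'$ be cycles of the same degree and let $x$ be any homogeneous element. Then $D(z\otimes z)=0$, and
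\begin{equation}\label{eq:tate}
\begin{aligned}
(z+z')\otimes(z+z')&=z\otimes z+z'\otimes z'+D(z\otimes z'),\\
\del x\otimes\del x&=D(x\otimes x+x\otimes\del x).
\end{aligned}
\end{equation}
So the rule gives an additive map $c\colon\bigoplus_iH_i(Q)\to H(T,D)$ with $c(bz)=b^2c(z)$. Since the Frobenius of $B$ is bijective, it is enough to show that $c$ is injective.

In terms of a homogeneous basis of $Q$, the image of $N$ consists of the symmetric tensors with zero diagonal. This has two consequences. First, $z\otimes z\in\im N$ implies $z=0$, because $B$ is reduced. Second, every element of $T_j$ killed by $N$ has the form $x\otimes x+Nu$, with $u\in T_j$ and $x\in Q_{j/2}$, because every element of $B$ is a square. Here and below, terms with a non-integer index are zero.

Suppose $\sum_iz_i\otimes z_i=Dw$, where $w$ has components only in degrees at most $j$. We show by induction on $j$ that every $z_i$ is a boundary. For $j\ll0$ we have $w=0$, and so all $z_i=0$. In general, the degree $j$ component of the equation reads $z_{j/2}\otimes z_{j/2}=Nw_j$. Hence $z_{j/2}=0$ and $Nw_j=0$. Write $w_j=x\otimes x+Nu$ as above, and set
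$$
w'=w+Du+x\otimes x+x\otimes\del x+z_{j/2-1}\otimes\del x.
$$
Then $w'$ has components only in degrees less than $j$. By \eqref{eq:tate} we have $Dw'=\sum_iz_i'\otimes z_i'$, where $z'_{j/2-1}=z_{j/2-1}+\del x$ and $z_i'=z_i$ for all other $i$. By induction every $z_i'$ is a boundary, and therefore so is every $z_i$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:char2}]
Let $R$ have characteristic $2$ and dimension $d$, and let $P\in\Perf^\fl(R)$ be non-exact. We may assume that $d\ge1$ and, by Lemma \ref{lem:reduce}, that $R$ is as in Setup \ref{setup}. Then $B$ is perfect, and we take $Q=P\otimes B$ above.

Form the double complex with one copy of $(T,\delta)$ for each integer, with consecutive copies joined by $N$. In every degree, the homology of its totalization is $H(T,D)$. Since $T$ is bounded, the spectral sequence that starts with the homology of $\delta$ converges. It gives a finite filtration of $H(T,D)$ whose factors are subquotients of the modules $H_j(T,\delta)$, one for each $j$. Combining this with \eqref{eq:frob}, Lemma \ref{lem:tate} and Lemma \ref{lem:basic}(3), we get
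$$
2^dh^B(P)\le\lambda\bigl(H(T,D)\bigr)\le h^B(P\otimes P)\le\rank(P)\,h^B(P).
$$
By Lemma \ref{lem:basic} we have $0<h^B(P)<\infty$, so $\rank P\ge2^d$. The second assertion of the theorem follows by applying the first to $P/2P$ over $R/2R$.
\end{proof}

\section{Counterexamples in Mixed Characteristic}\label{sec:counter}

The examples of Iyengar and Walker \cite{IW} are cones of an endomorphism $\omega$ of degree $-2$ of a Koszul complex. In residual characteristic $2$ such a cone is too large, because $\omega^2$ vanishes modulo $2$. We use this vanishing to attach a third copy of the Koszul complex. When $2$ is one of the parameters, the null-homotopy of $\omega^2$ survives modulo $\fm$, and it produces further cancellation.

\begin{proof}[Proof of Theorem \ref{thm:counter}]
Let $x_1=2,x_2,\dots,x_d$ be a system of parameters. Let $K$ be the Koszul complex on it, that is, the exterior algebra on $e_1,\dots,e_d$ with differential $\del=\sum_jx_j\iota_j$. Here $\iota_j$ is contraction with the $j$-th dual basis vector. Let $s$ be left multiplication by $e_1$. Fix $m\ge 2$ with $2m\le d$, and put
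$$
\omega_j=\iota_{2j-1}\iota_{2j}\quad(1\le j\le m),\qquad\omega=\sum_j\omega_j,\qquad\gamma=\sum_{i<j}\omega_i\omega_j.
$$
The $\omega_j$ have square zero, and they commute with one another and with $\del$. The operator $s\iota_j+\iota_js$ is $1$ for $j=1$ and $0$ otherwise. It follows that
\begin{equation}\label{eq:relations}
\omega^2=2\gamma,\qquad\del s+s\del=2,\qquad s\omega-\omega s=\iota_2.
\end{equation}
Define $P_j=K_j\oplus K_{j-1}\oplus K_{j-2}$, with differential
$$
\del^P(u,v,w)=(\del u,\ \omega u-\del v,\ -s\gamma u+\omega v+\del w).
$$
Its square sends $(u,v,w)$ to $(0,0,\omega^2u-(s\del+\del s)\gamma u)$, which is zero by \eqref{eq:relations}. The complex $P$ lies in degrees $[0,d+2]$. It is filtered by three shifts of $K$, so its homology has finite length. Also $H_0(P)=R/(x_1,\dots,x_d)\ne0$. Its minimal summand has total rank $\beta(P)$, which we now estimate.

The operators $\omega$, $\gamma$ and $s$ do not involve $e_j$ for $j>2m$. So each such $e_j$ merely doubles $P\otimes k$, and it suffices to compute when $d=2m$.

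Put $V=K\otimes k$. The differential of $P\otimes k$ is $(u,v,w)\mapsto(0,\omega u,s\gamma u+\omega v)$. Its rank is $2r+\rho$, where $r$ is the rank of $\omega$ on $V$, and $\rho$ is the rank of the map $\ker\omega\to V/\omega V$ induced by $s\gamma$. Thus
$$
\beta(P)=3\cdot2^{2m}-4r-2\rho.
$$

As $\chr k=2$, the space $V$ is free of rank one over $E_1\otimes_k\cdots\otimes_kE_m$, where
$$
E_j=k[\iota_{2j-1},\iota_{2j}]/(\iota_{2j-1}^2,\iota_{2j}^2).
$$
Write $E_j=U_j\oplus N_j$, where $U_j$ has basis $1,\omega_j$ and $N_j$ has basis $\iota_{2j-1},\iota_{2j}$. The operator $\omega_j$ is exact on $U_j$ and zero on $N_j$. By the K\"unneth formula, $\ker\omega/\im\omega$ has dimension $2^m$. So $2r=2^{2m}-2^m$.

Since $\omega^2=0$ on $V$, the operator $\omega(s\gamma)\omega$ factors through the map that defines $\rho$. By \eqref{eq:relations}, it equals $\iota_2\omega\gamma$. Let $\omega'$ and $\gamma'$ be defined like $\omega$ and $\gamma$, using only $\omega_2,\dots,\omega_m$. Since $\iota_2\omega_1=0$, we have $\iota_2\omega\gamma=\iota_2\omega'\gamma'$. Let $f$ be the rank of
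$$
\omega'\gamma'=\sum_{2\le i<j<l\le m}\omega_i\omega_j\omega_l\qquad\text{on}\qquad E'=E_2\otimes_k\cdots\otimes_kE_m.
$$
As $\iota_2$ has rank $2$ on $E_1$, we get $\rho\ge2f$. Altogether,
\begin{equation}\label{eq:beta}
\beta(P)\le2^{2m}+2^{m+1}-4f.
\end{equation}

Take $m=6$. Expanding each $E_j$ as $U_j\oplus N_j$ splits $E'$ into summands stable under $\omega'\gamma'$. There are $\binom53=10$ summands with three factors $U_j$ and two factors $N_j$, and on each of them $\omega'\gamma'$ has rank $4$. So $f\ge40$, and \eqref{eq:beta} gives $\beta(P)\le2^{12}-32$. For every $d\ge12$ we therefore have a complex with $\beta(P)\le\frac{127}{128}2^d$.

For the asymptotic statement, take $m=\lfloor d/2\rfloor$. Let $H=k[a,b]/(a^2,b^2)$. Make the tensor product over $k$ of two $H$-modules into an $H$-module by letting $a$ act as $a\otimes1+1\otimes a$ and $b$ act as $b\otimes1+a\otimes a+1\otimes b$. If $a$ acts on $E_j$ as $\omega_j$ and $b$ acts as $0$, then $a$ and $b$ act on $E'$ as $\omega'$ and $\gamma'$. The tensor product of a free $H$-module with any finite $H$-module is free, as one sees from a composition series of the latter.

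The ring $H$ is local and self-injective, with socle spanned by $ab$. This element acts nontrivially on a tensor product of three of the $E_j$. Such a product is therefore the direct sum of $H$ and a module of dimension $60$. Group the factors of $E'$ in threes, and put $t=\lfloor(m-1)/3\rfloor$. Then $E'$ has a free summand of dimension at least $(1-(15/16)^t)4^{m-1}$. So $4f\ge(1-(15/16)^t)4^{m-1}$, and \eqref{eq:beta} gives
$$
\frac{\beta(P)}{2^d}\le\frac34+\frac14\Bigl(\frac{15}{16}\Bigr)^t+2^{1-m}.
$$
The right side tends to $\frac34$ as $d\to\infty$. For each $d$, use the smaller of the two complexes we have constructed.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:class}]
If $\dim R/2R=d$, apply Theorem \ref{thm:char2}. Otherwise, either $2$ is a unit or $2$ is part of a system of parameters. In the first case a counterexample is given by \cite{IW}; see \cite[Remark 4.2]{VW}. In the second case one is given by Theorem \ref{thm:counter}.
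\end{proof}

\begin{thebibliography}{CLMST}

\bibitem[AB]{AB} L.~L.~Avramov and R.-O.~Buchweitz, \emph{Lower bounds for Betti numbers}, Compositio Math. \textbf{86} (1993).

\bibitem[BHM]{BHM} B.~Bhatt, M.~Hochster and L.~Ma, \emph{Lim Cohen-Macaulay sequences of modules}, arXiv:2410.18372.

\bibitem[BS]{BS} B.~Bhatt and P.~Scholze, \emph{Prisms and prismatic cohomology}, Ann. of Math. \textbf{196} (2022).

\bibitem[Bou]{Bourbaki} N.~Bourbaki, \emph{Commutative algebra, Chapters 1--7}, Springer, 1989.

\bibitem[BH]{BH} W.~Bruns and J.~Herzog, \emph{Cohen-Macaulay rings}, revised ed., Cambridge Univ. Press, 1998.

\bibitem[CLMST]{CLMST} H.~Cai, S.~Lee, L.~Ma, K.~Schwede and K.~Tucker, \emph{Perfectoid signature, perfectoid Hilbert-Kunz multiplicity, and an application to local fundamental groups}, arXiv:2209.04046. Numbering as cited in \cite{Ma}.

\bibitem[Cis]{Cisinski} D.-C.~Cisinski, \emph{Descente par \'eclatements en $K$-th\'eorie invariante par homotopie}, Ann. of Math. \textbf{177} (2013).

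\bibitem[DP]{DP} A.~Dold and D.~Puppe, \emph{Homologie nicht-additiver Funktoren. Anwendungen}, Ann. Inst. Fourier \textbf{11} (1961).

\bibitem[GS]{GS} H.~Gillet and C.~Soul\'e, \emph{Intersection theory using Adams operations}, Invent. Math. \textbf{90} (1987).

\bibitem[IW]{IW} S.~B.~Iyengar and M.~E.~Walker, \emph{Examples of finite free complexes of small rank and small homology}, Acta Math. \textbf{221} (2018).

\bibitem[Kur]{Kurano} K.~Kurano, \emph{Test modules to calculate Dutta multiplicities}, J. Algebra \textbf{236} (2001).

\bibitem[KR]{KR} K.~Kurano and P.~C.~Roberts, \emph{Adams operations, localized Chern characters, and the positivity of Dutta multiplicity in characteristic $0$}, Trans. Amer. Math. Soc. \textbf{352} (2000).

\bibitem[Ma]{Ma} L.~Ma, \emph{A short proof of Serre positivity}, arXiv:2611.31796.

\bibitem[OAI]{OAI} OpenAI, \emph{Positivity of Serre's intersection multiplicity}, preprint, 2026, \url{https://github.com/openai/math}.

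\bibitem[RG]{RG} M.~Raynaud and L.~Gruson, \emph{Crit\`eres de platitude et de projectivit\'e}, Invent. Math. \textbf{13} (1971).

\bibitem[TT]{TT} R.~W.~Thomason and T.~Trobaugh, \emph{Higher algebraic $K$-theory of schemes and of derived categories}, The Grothendieck Festschrift III, Birkh\"auser, 1990.

\bibitem[Van]{V} K.~VandeBogert, \emph{Carlsson's conjecture and the generalized total rank conjecture in characteristic two}, arXiv:2607.22844.

\bibitem[VW]{VW} K.~VandeBogert and M.~E.~Walker, \emph{The Total Rank Conjecture in characteristic two}, arXiv:2305.09771.

\bibitem[Wal]{Walker} M.~E.~Walker, \emph{Total Betti numbers of modules of finite projective dimension}, Ann. of Math. \textbf{186} (2017).

\bibitem[Wei]{Weibel} C.~A.~Weibel, \emph{Mayer-Vietoris sequences and module structures on $NK_*$}, Algebraic $K$-theory (Evanston, 1980), Lecture Notes in Math. \textbf{854}, Springer, 1981.

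\end{thebibliography}

\end{document}
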